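\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainthm}{Theorem}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\Cp}{\mathbf C_p}
\newcommand{\Qb}{\overline{\mathbf Q}_p}
\newcommand{\cH}{\mathcal H}
\newcommand{\gtemp}{\pi_1^{\mathrm{temp}}}
\newcommand{\gtop}{\pi_1^{\mathrm{top}}}
\newcommand{\Htop}{H_{\mathrm{top}}}
\newcommand{\Hur}{H_{\mathrm{ur}}}

\begin{document}
\title{Topological coverings and anabelian geometry\\ in higher dimension over $\Qb$}
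\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}
This paper asks how much of a $p$-adic variety of arbitrary dimension can be read on the topology of its finite étale coverings, when no Galois action is given.

Over an algebraically closed field of characteristic $0$, the profinite fundamental group and the étale homotopy type are constant in smooth proper families. Over $\Qb$ there is one more piece of information: some finite étale morphisms are covering maps for the Berkovich topology, and others are not. André's tempered fundamental group \cite{andre} rests on this distinction. For a hyperbolic curve, Mochizuki \cite{mochi} recovered from the tempered group the graph of the stable reduction, and Lepage \cite{lep1} the lengths of its edges when the curve is a Mumford curve; the latter paper raises the problem of finding out how far this dependence goes. Lepage \cite{lep2} then recovered the whole Berkovich topological space under a hypothesis of resolution of nonsingularities, since proved for all hyperbolic curves over $\Qb$ by Mochizuki and Tsujimura \cite{MT}. The curve itself was recovered, up to Galois conjugation, for punctured Tate curves in \cite{lep2} and in genus $0$ by Tsujimura \cite{tsu}.

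In higher dimension, Schmidt and Stix \cite{SS} showed that smooth subvarieties of products of hyperbolic curves over a finitely generated field of characteristic $0$ are determined by their étale homotopy types. The Galois group of the base field is essential there. We will prove a purely geometric theorem for the projective varieties of the same class.

Fix a prime $\ell\neq p$. Let $X$ and $Y$ be smooth projective connected varieties over $\Qb$. An isomorphism between their profinite fundamental groups matches the finite étale coverings of $X$ with those of $Y$. Call it \emph{admissible} if, among the $\Z/\ell$-coverings $X''\to X'$ of finite étale coverings $X'$ of $X$, the topological ones correspond exactly to the topological ones over $Y$.

\begin{mainthm}
Assume that $X$ and $Y$ can be embedded in products of projective curves of genus $\geq2$. There is an admissible isomorphism between their fundamental groups if and only if there are varieties $X_1,\dots,X_r$ and elements $\sigma_1,\dots,\sigma_r$ of $\Gal(\Qb/\Q_p)$ such that
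\[X\simeq X_1\times\cdots\times X_r,\qquad Y\simeq X_1^{\sigma_1}\times\cdots\times X_r^{\sigma_r}.\]
\end{mainthm}

This is theorem~(\ref{main}). It is a consequence of theorem~(\ref{images}), which applies to arbitrary $X$ and $Y$. Every smooth projective variety is the image by a finite morphism of a variety of this class. We will deduce that such a variety is determined, up to the same conjugations, by its tempered homotopy type (theorem~(\ref{tempered})). If the étale homotopy type is given together with the topological coverings, it is determined among \emph{all} smooth projective varieties (theorem~(\ref{strong})).

The typical example is a smooth ample divisor $X$ in a product $P$ of three curves. Its fundamental group is that of $P$, so it might seem that the coverings of $X$ can remember only $P$. But a covering which is not topological over $P$ may become topological over $X$, and we will see that these failures of the Lefschetz theorem locate every point of $X$ in $P$ (proposition~(\ref{locate})). The reason is that knowing the topological $\Z/\ell$-coverings amounts to knowing which pro-$\ell$ elements of the fundamental group have a fixed point on the Berkovich space of the universal pro-covering. By resolution of nonsingularities, there are such elements whose fixed points all lie above an arbitrarily small box in $P$. The tempered homotopy type detects the same elements, by a Borsuk--Ulam argument.

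After these steps, carried out in sections~\ref{secell} and~\ref{secsub}, it remains to recover the factors of $P$. This is the one-dimensional case of the theorem, which we prove in section~\ref{seccurves}. An admissible isomorphism gives a bijection on points that respects the zeros of the differential forms attached to $\Z_p$-torsors; here we follow ideas of \cite{lep2} and \cite{lep3}. By watching how a zero moves when the torsor is perturbed, we will obtain a map between finite extensions of $\Q_p$ and $\Cp$ which is both additive and multiplicative. This is where the $\sigma_i$ come from. The results are put together in section~\ref{secmain}.

We only consider projective varieties over $\Qb$. We do not know whether the tempered fundamental group alone is enough in dimension $\geq 2$: our proof uses finite topological coverings, which that group does not obviously distinguish from other finite coverings.

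\section{Topological coverings and elliptic elements}\label{secell}
\subsection{Definition}
Unless otherwise stated, a \emph{variety} is smooth, projective and connected over $\Qb$, and a \emph{hyperbolic curve} is a variety of dimension $1$ and genus $\geq 2$. We normalize $|p|=p^{-1}$. Homomorphisms of profinite groups are continuous.

For a variety $X$, let $|X|$ be the compact space underlying the Berkovich analytification of $X_{\Cp}$, and let $\pi_X$ be the profinite fundamental group. An open subgroup $U$ of $\pi_X$ corresponds to a finite étale covering $X_U$. The group $\pi_X$ acts on the compact space
\[\widetilde X=\varprojlim_U|X_U|,\]
and $\widetilde X/U=|X_U|$. The stabilizer $D_x$ of $x\in\widetilde X$ is the image of the absolute Galois group of the completed residue field $\cH(x_0)$, where $x_0$ is the image of $x$ in $|X|$. We also write $D_{x_0}$ for this group up to conjugation. A finite Galois covering is \emph{topological}, that is, induces a covering map of topological spaces, if and only if all the $D_x$ have trivial image in its Galois group \cite[III.1.2.1]{andre}. A character $\chi:U\to\Z/n$ is called topological if the covering of $X_U$ that it defines is.

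A morphism $f:X\to Y$ induces $f_*:\pi_X\to\pi_Y$ and an equivariant continuous map $\widetilde X\to\widetilde Y$, well defined up to the action of $\pi_Y$. The same holds for the canonical isomorphism of $\Q_p$-schemes $X\to X^\sigma$, $x\mapsto\sigma x$, attached to $\sigma\in\Gal(\Qb/\Q_p)$, because $\sigma$ extends to an isometry of $\Cp$.

An element $\gamma$ of a profinite group is an \emph{$\ell$-element} if $\gamma^{\ell^n}\to1$. Under a surjection of profinite groups, every $\ell$-element lifts to an $\ell$-element.

\begin{dfn}
An element of $\pi_X$ is \emph{elliptic} if it is an $\ell$-element and has a fixed point in $\widetilde X$. We denote by $E_X$ the set of elliptic elements.\\
An isomorphism $\phi:\pi_X\to\pi_Y$ is \emph{admissible} if, for every open subgroup $U$ and every $\chi:U\to\Z/\ell$, the character $\chi$ is topological if and only if $\chi\circ\phi^{-1}$ is.
\end{dfn}

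By compactness, $\gamma$ has a fixed point in $\widetilde X$ as soon as it has one in $|X_N|$ for every open normal subgroup $N$.

\begin{lem}\label{criterion}
\begin{enumerate}[(i)]
\item A character $\chi:U\to\Z/\ell$ is topological if and only if it vanishes on $E_X\cap U$.
\item An $\ell$-element $\gamma$ is not elliptic if and only if there are an open subgroup $U\ni\gamma$ and a topological character $\chi:U\to\Z/\ell$ such that $\chi(\gamma)\neq0$.
\end{enumerate}
Hence $\phi:\pi_X\to\pi_Y$ is admissible if and only if $\phi(E_X)=E_Y$.
\end{lem}
\begin{proof}
If $\chi$ is nonzero on $D_x\cap U$, it is nonzero on an $\ell$-element of this group. This gives (i) and one implication of (ii).

Assume that $\gamma$ is not elliptic. There is an $N$ such that $\gamma$ has no fixed point in $|X_N|$. Let $A\subset\pi_X/N$ be the nontrivial cyclic $\ell$-group generated by $\gamma$, let $U$ be its preimage, and let $\chi:U\to A/A^\ell\simeq\Z/\ell$. The stabilizer in $A$ of a point of $|X_N|$ is a proper subgroup, so it lies in $A^\ell$. Thus $\chi$ is topological, and $\chi(\gamma)\neq0$.
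\end{proof}

We will say that $Y$ is a \emph{partial conjugate} of $X$ if $X\simeq\prod_b X_b$ and $Y\simeq\prod_b X_b^{\sigma_b}$ for some varieties $X_b$ and some $\sigma_b\in\Gal(\Qb/\Q_p)$.

\begin{lem}\label{converse}
One has $E_{X_1\times X_2}=E_{X_1}\times E_{X_2}$. In particular, if $Y$ is a partial conjugate of $X$, there is an admissible isomorphism $\pi_X\to\pi_Y$.
\end{lem}
\begin{proof}
One inclusion is given by the projections. Assume that $\gamma_i$ fixes a point $x_i$ of a finite Galois covering of $X_i$, for $i=1,2$. As $\Cp$ is algebraically closed, the tensor product norm on $\cH(x_1)\widehat\otimes_{\Cp}\cH(x_2)$ is multiplicative \cite[cor. 3.14]{poineau}. It defines a point of the product of the two coverings, which is fixed by $(\gamma_1,\gamma_2)$. These products are cofinal among the coverings of $X_1\times X_2$.
\end{proof}

\subsection{Reminder on the $\ell$-adic characters of a curve}\label{reminder}
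Let $Y$ be a hyperbolic curve and let $\Sigma\subset|Y|$ be the skeleton of its stable model. It is a finite graph, a deformation retract of $|Y|$, and its complement is a disjoint union of open disks. A point $v$ of type 2 has a smooth projective residue curve $Y_v$, whose genus is called the genus of $v$. The points of positive genus are vertices of $\Sigma$. A \emph{loop} will be a subset of $|Y|$ homeomorphic to a circle; every loop lies in $\Sigma$.

For $\chi\in H^1(Y,\Z_\ell)=\Hom(\pi_Y,\Z_\ell)$, set
\[\Supp\chi=\{y\in|Y|\ :\ \chi(D_y)\neq0\}.\]
Since $\Z_\ell$ is torsion free, the support of the pullback of $\chi$ to a finite étale covering is the preimage of $\Supp\chi$.

The maximal pro-$\ell$ quotient of $\pi_Y$ is the pro-$\ell$ fundamental group of a graph of groups on $\Sigma$ (\cite[ex. 2.10, ex. 3.10]{mochi}; see also \cite[\S1.2]{lep1}). The image of $D_y$ in it is trivial if $y\notin\Sigma$, is the group of an edge if $y$ is interior to this edge, and is the group of the vertex $y$ otherwise. Let $\Htop$ be the module of characters with empty support, and $\Hur$ that of characters which vanish on the groups of all edges. After choosing a generator of $\Z_\ell(1)$, one has the exact sequences
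\begin{gather*}
0\to\Htop=H^1(\Sigma,\Z_\ell)\to\Hur\to\bigoplus_vH^1(Y_v,\Z_\ell)\to0,\\
0\to\Hur\to H^1(Y,\Z_\ell)\to H_1(\Sigma,\Z_\ell)\to0,
\end{gather*}
where the last map is given by the restrictions to the groups of the edges. Moreover $\Hur$ is the orthogonal of $\Htop$ for the cup product \cite[IX, \S2, \S12]{sga7}.

\begin{lem}\label{supports}
\begin{enumerate}[(i)]
\item The supports of the elements of $\Hur$ are exactly the sets of points of positive genus.
\item Every support is a closed subgraph of $\Sigma$, and every infinite support contains a loop. The minimal infinite supports are exactly the loops.
\item If $\gamma\in\pi_Y$ is an $\ell$-element and $\gamma^{\ell^n}$ is elliptic for some $n$, then $\gamma$ is elliptic.
\end{enumerate}
\end{lem}
\begin{proof}
The first exact sequence gives (i). The support of any $\chi$ is the union of some vertices and of the closed edges occurring in its image in $H_1(\Sigma,\Z_\ell)$. If it is infinite, this cycle is nonzero, so the support contains a loop. Conversely, given a loop, choose $\chi$ lifting its homology class. At every vertex $v$ outside the loop, $\chi$ defines an element of $H^1(Y_v,\Z_\ell)$. After subtracting an element of $\Hur$ with these components, we get a character whose support is the loop. This proves (ii).

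For (iii), assume that $\gamma$ is not elliptic, and take $U$ and $\chi$ as in lemma~(\ref{criterion}). As $|Y_U|$ is homotopy equivalent to a graph, $\chi$ lifts to a character $U\to\Z_\ell$ with empty support. This lift is nonzero on $\gamma^{\ell^n}$, which is therefore not elliptic.
\end{proof}

We will use resolution of nonsingularities in the following form.

\begin{thm}[{Mochizuki, Tsujimura, \cite[th. A]{MT}}]\label{rns}
Let $v\in|Y|$ be of type 2. There is a finite étale Galois covering of $Y$ in which every point above $v$ has positive genus.
\end{thm}

The cited theorem gives a covering in which a point above $v$ is a vertex of the stable skeleton. If this vertex has genus $0$, its group in the graph of groups is the pro-$\ell$ fundamental group of a projective line minus at least three points. This group embeds in the pro-$\ell$ fundamental group of the curve \cite[prop. 2.5]{mochi}, so a further covering makes the genus positive. One then takes a Galois closure.

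\begin{lem}\label{arcs}
Let $I\subset|Y|$ be an arc whose two end points are of type 2. There are a finite étale covering $Y_2\to Y$ and a loop of $Y_2$, containing points of positive genus, whose image is $I$.
\end{lem}
\begin{proof}
By theorem~(\ref{rns}), there is a Galois covering $Y_1\to Y$ in which the points above the end points of $I$ have positive genus. Lift $I$ to an arc $I_1$, with end points $u$ and $v$. Take a class in $\Hur$ for $Y_1$ whose components at $u$ and $v$ are nonzero modulo $\ell$ and whose other components are zero, and let $Y_2\to Y_1$ be the $\Z/\ell$-covering it defines. The points $u$ and $v$ have one preimage each, and every other point has $\ell$ preimages. So the preimage of $I_1$ consists of $\ell$ arcs with the same end points and disjoint interiors. Two of them form a loop.
\end{proof}

\section{Subvarieties of a product of curves}\label{secsub}
\subsection{Recovering the points from the elliptic elements}
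Let $C$ be a hyperbolic curve. For $\delta\in\pi_C$, let $\Phi(\delta)\subset|C|$ be the image of the set of fixed points of $\delta$ in $\widetilde C$. It depends only on the conjugacy class of $\delta$.

\begin{prop}\label{locate}
Let $X$ be a variety, let $f_i:X\to C_i$, $1\leq i\leq m$, be nonconstant morphisms to hyperbolic curves, and let $f=(f_i):X\to\prod C_i$. For $z=(z_i)\in\prod C_i(\Qb)$, the following are equivalent:
\begin{enumerate}[(i)]
\item $z\in f(X)$;
\item for all neighborhoods $B_i$ of $z_i$ in $|C_i|$, there is $\gamma\in E_X$ such that $\Phi(f_{i*}\gamma)\subset B_i$ for every $i$.
\end{enumerate}
\end{prop}
\begin{proof}
Assume (ii). A fixed point of $\gamma$ maps to a fixed point of $f_{i*}\gamma$, so the image of $|X|$ in $\prod|C_i|$ meets $\prod B_i$. This image is compact, hence contains $z$. The only point of $|\prod C_i|$ whose projections are the rigid points $z_i$ is the rigid point $z$. Thus $z\in f(X)$.

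Assume now $z=f(x)$. Choose $x'$ such that $f_i(x')\neq z_i$ for all $i$, and let $W\to X$ be the normalization of an irreducible curve through $x$ and $x'$. Every $W\to C_i$ is finite. Choose $w\in\widetilde W$ above a point of type 2 so close to a preimage of $x$ that its image $v_i\in\widetilde C_i$ lies above $B_i$ for every $i$.

By theorem~(\ref{rns}) and lemma~(\ref{supports}), there are an open subgroup $U_i\subset\pi_{C_i}$ and a character $\chi_i:U_i\to\Z_\ell$ whose support is reduced to the image of $v_i$. Let $D$ be the open subgroup of $D_w$ formed by the elements that map into every $U_i$. Since $W\to C_i$ is finite, the image of $D$ has finite index in $D_{v_i}$, so $\chi_i$ is nonzero on it. The image of
\[(\chi_1,\dots,\chi_m):D\to\Z_\ell^m\]
is thus a submodule contained in no coordinate hyperplane. It therefore contains a vector with no zero coordinate. Lift this vector to an $\ell$-element of $D$, and let $\gamma\in E_X$ be the image of this element. As $\chi_i(f_{i*}\gamma)\neq0$, every fixed point of $f_{i*}\gamma$ lies above $\Supp\chi_i$. Hence $\Phi(f_{i*}\gamma)$ is reduced to the image of $v_i$, which is in $B_i$.
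\end{proof}

\begin{cor}\label{lefschetz}
Let $P$ be a product of hyperbolic curves. Consider the smooth subvarieties $X\subset P$ such that $\pi_X\to\pi_P$ is an isomorphism, for example smooth complete intersections of ample divisors, of dimension $\geq2$. Then $X$ is determined by the subset $E_X$ of $\pi_P$. If $X\neq P$, there is an open subgroup $U$ such that $\gtop(X_U)\to\gtop(P_U)$ is not an isomorphism.
\end{cor}
\begin{proof}
The first assertion is proposition~(\ref{locate}). If $X\neq P$, it follows that $E_X\subsetneq E_P$. By lemma~(\ref{criterion}), some character $U\to\Z/\ell$ is then topological for $X$ but not for $P$.
\end{proof}

\subsection{Fibrations}
A \emph{fibration} of $X$ will be a surjective morphism with connected fibers $f:X\to C$ onto a hyperbolic curve, considered up to isomorphism of $C$. Then $f_*$ is surjective.

The profinite fundamental group detects fibrations. This is due, in a more precise form, to Hughes, Llosa Isenrich, Py, Stover and Vidussi \cite{HLPSV}; see also \cite{cat2}. We include a proof of the version that we need.

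\begin{lem}\label{fibrations}
Let $\phi:\pi_X\to\pi_Y$ be an isomorphism. For every fibration $g:Y\to C'$, there is a fibration $f:X\to C$ such that $\phi(\Ker f_*)=\Ker g_*$.
\end{lem}
\begin{proof}
Embed $\Qb$ and $\Q_\ell$ in $\mathbf C$, and write $H^1(X)=\Hom(\pi_X,\Q_\ell)\otimes\mathbf C$, which is the first complex cohomology group of $X(\mathbf C)$. We identify $H^1(X)$ and $H^1(Y)$ by $\phi$. We use Catanese's isotropic subspace theorem \cite[th. 1.10]{cat}: two independent classes of $H^1(X)$ with zero cup product lie in $f^*H^1(C)$ for some fibration $f$. The subspaces attached to two different fibrations meet in $0$, since a nonzero holomorphic form pulled back from the base determines the fibration.

Two classes of $H^1(C')$ with zero cup product have zero cup product in the cohomology of $\pi_{C'}$, hence also on $X$. As $\dim H^1(C')\geq4$, any two nonzero classes are orthogonal to a third one which is proportional to neither. Therefore $g^*H^1(C')\subset f^*H^1(C)$ for a single fibration $f$. Applying the same argument to $f$, we get equality. In particular $C$ and $C'$ have the same genus.

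Let $C'_1\to C'$ be a finite étale Galois covering with group $G$, and let $Y_1$ and $X_1$ be the corresponding $G$-coverings of $Y$ and $X$. By the above, $Y_1\to C_1'$ corresponds to a fibration $X_1\to C_1$ with $H^1(C_1)=H^1(C'_1)$. By uniqueness $G$ acts on $C_1$, and it does so faithfully because it acts faithfully on $H^1(C'_1)$. Taking invariants, we see that $X\to C_1/G$ is $f$. The Riemann--Hurwitz formula now shows that $C_1\to C$ is étale, so that $X_1=X\times_CC_1$. Thus $\phi(\Ker f_*)\subset\Ker g_*$, and the other inclusion follows by symmetry.
\end{proof}

\begin{lem}\label{descent}
In lemma~(\ref{fibrations}), if $\phi$ is admissible, so is the induced isomorphism $\bar\phi:\pi_C\to\pi_{C'}$.
\end{lem}
\begin{proof}
Let $\delta\in E_C$ fix $v\in\widetilde C$. Choose a smooth projective curve $W\to X$ which is finite over $C$. After conjugating $\delta$, we may assume that $v$ is the image of some $w\in\widetilde W$. The image of $D_w$ is open in $D_v$, so some power $\delta^{\ell^n}$ is the image of an $\ell$-element of $D_w$. Hence $\delta^{\ell^n}=f_*\gamma$ with $\gamma\in E_X$. Then $\bar\phi(\delta)^{\ell^n}=g_*\phi(\gamma)$ is elliptic, and so is $\bar\phi(\delta)$ by lemma~(\ref{supports}). The same argument applies to $\bar\phi^{-1}$.
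\end{proof}

\section{Case of a curve}\label{seccurves}
The goal of this section is the following statement.

\begin{thm}\label{curves}
Let $C$ and $C'$ be hyperbolic curves and let $\phi:\pi_C\to\pi_{C'}$ be admissible. There are $\sigma\in\Gal(\Qb/\Q_p)$ and a $\Qb$-isomorphism $C^\sigma\to C'$ such that $\phi$ is induced, up to conjugation, by $C\to C^\sigma\to C'$.
\end{thm}

In the whole section, a \emph{covering} is a curve $Y=C_U$, and $Y'$ denotes $C'_{\phi(U)}$. For a character $c$ of $U=\pi_Y$, we write $c'=c\circ\phi^{-1}$.

\subsection{Points of type 2 and disks}
The following two lemmas are a variant of the reconstruction of the Berkovich space in \cite[\S3]{lep2}. The use of the filtration of $H^1$ is in the spirit of \cite{combgc}.

\begin{lem}\label{type2}
There is a $\phi$-equivariant bijection $h$ between the points of $\widetilde C$ and of $\widetilde C'$ that lie above points of type 2. For every covering $Y$, the induced bijection between the points of type 2 of $|Y|$ and $|Y'|$ preserves the points of positive genus, and matches the sets of points of type 2 of the loops.
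\end{lem}
\begin{proof}
Let $Y$ be a covering. A character $\pi_Y\to\Z_\ell$ is in $\Htop$ if and only if it vanishes on the elliptic elements. So $\chi\mapsto\chi'$ preserves $\Htop$. It also preserves its orthogonal $\Hur$, since the cohomology of $Y$ is that of $\pi_Y$. A group is not the union of two proper subgroups, so $\Supp\chi_1$ meets $\Supp\chi_2$ if and only if there is an elliptic element on which neither $\chi_1$ nor $\chi_2$ vanishes. Thus disjointness of supports is preserved.

By lemma~(\ref{supports}), for $\chi_1,\chi_2\in\Hur$, one has $\Supp\chi_1\subset\Supp\chi_2$ if and only if every support of an element of $\Hur$ which is disjoint from $\Supp\chi_2$ is disjoint from $\Supp\chi_1$. It follows that there is a unique bijection $h_Y$ between the points of positive genus of $Y$ and $Y'$ such that $\Supp\chi'=h_Y(\Supp\chi)$ for all $\chi\in\Hur$.

Supports commute with pullbacks. Hence, if $v_1\in|Y_1|$ lies above a point $v\in|Y|$ of positive genus, $h_{Y_1}(v_1)$ lies above $h_Y(v)$. The $h_Y$ are also compatible with conjugation in $\pi_C$. By theorem~(\ref{rns}), a point of $\widetilde C$ above a point of type 2 has an image of positive genus in all sufficiently large coverings. In the limit we get an equivariant map $h$, whose inverse is the map attached to $\phi^{-1}$.

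By equivariance $D_{h(v)}=\phi(D_v)$. So, for every $\chi\in H^1(Y,\Z_\ell)$, the map $h$ sends the points of type 2 of $\Supp\chi$ onto those of $\Supp\chi'$. These points are dense in the supports, and the loops are the minimal infinite supports. This gives the last assertion.
\end{proof}

A \emph{disk} of $Y$ with boundary $w$, where $w$ is of type 2, will be a connected component of $|Y|\setminus\{w\}$ which does not meet the skeleton. It is isomorphic to an open disk.

\begin{lem}\label{disks}
For every disk $B$ of $Y$ with boundary $w$, the map $h$ sends the points of type 2 of $B$ onto those of a disk $h(B)$ of $Y'$ with boundary $h(w)$.
\end{lem}
\begin{proof}
Let $u\neq v$ be points of type 2 in the same component of $|Y|\setminus\{w\}$, and join them by an arc $I$ avoiding $w$. By lemma~(\ref{arcs}), $I$ is the image of a loop of a covering $Y_2$. The corresponding loop of $Y_2'$ has an image in $|Y'|$ which is connected, contains $h(u)$ and $h(v)$, and avoids $h(w)$. By symmetry, $h$ matches the components of $|Y|\setminus\{w\}$ and of $|Y'|\setminus\{h(w)\}$.

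A component which meets the skeleton and meets no loop contains a vertex of valency $\leq1$, and this vertex has positive genus by stability. So a component is a disk if and only if it meets no loop and contains no point of positive genus. We conclude by lemma~(\ref{type2}).
\end{proof}

\subsection{Differential forms attached to $\Z_p$-torsors}
Fix a generator of $\Z_p(1)$, so that $\Hom(\pi_Y,\Q_p)=H^1(Y,\Q_p(1))$. We will use the Hodge--Tate map
\[H^1(Y,\Q_p(1))\to H^0(Y_{\Cp},\Omega^1),\qquad c\mapsto\omega_c.\]
It is $\Q_p$-linear and functorial in $Y$. It is Galois equivariant when a model of $Y$ over a finite extension of $\Q_p$ is given, and its image spans $H^0(Y_{\Cp},\Omega^1)$ over $\Cp$ \cite{tate}. If $c$ is the Kummer class of an invertible function $f$ on an analytic domain, then $\omega_c=df/f$ on this domain \cite[lem. 3.24]{scholze}.

Let $c:\pi_Y\to\Z_p$, and let $B$ be a disk of $Y$ with coordinate $t$. On every closed disk $B_0\subset B$, the class $c$ is a Kummer class (\cite{lep2}, \cite[\S1]{lep3}). Indeed, on a slightly larger closed disk, $c$ modulo $p^n$ is the class of an invertible function $f_n$, with $f_{n+1}=f_ng_n^{p^n}$. We may take all these functions equal to $1$ at a given point of $B_0$. Then $|g_n-1|\leq\rho$ on $B_0$ for some $\rho<1$ independent of $n$, and $(f_n)$ converges on $B_0$ to a function $f$ whose class is $c$.

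For $w$ of type 2, set $\|c\|_w=\max_{\gamma\in D_w}|c(\gamma)|$. By lemma~(\ref{type2}),
\begin{equation}\label{eqnorm}
\|c'\|_{h(w)}=\|c\|_w.
\end{equation}
Let $w=w(a,r)\in B_0$ be the point attached to the closed disk of center $a$ and radius $r$, and write $\partial=d/dt$. Then
\begin{equation}\label{eqest}
r\,|\partial f/f|_w\leq\|c\|_w\leq p^2\,|f/f(a)-1|_w.
\end{equation}
Indeed, $\|c\|_w\leq p^{-n}$ if and only if $f$ is a $p^n$th power in $\cH(w)$. If $f=g^{p^n}$, then $\partial f/f=p^n\partial g/g$ and $|\partial g/g|_w\leq1/r$, which gives the first inequality. If $|f/f(a)-1|_w<p^{-n-\frac1{p-1}}$, the binomial series provides a $p^n$th root of $f$, which gives the second.

We write $x\asymp y$ when $x/y$ stays between two positive constants. Assertion (iii) below is proved for Tate curves in \cite{lep2}, and the argument for (i) is that of \cite[\S4]{lep3}.

\begin{prop}\label{zeros}
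Let $Y$ be a covering.
\begin{enumerate}[(i)]
\item There is a bijection $h:Y(\Cp)\to Y'(\Cp)$ which maps the $\Cp$-points of every disk $B$ onto those of $h(B)$.
\item If $t$ and $t'$ are local coordinates at $z$ and $h(z)$, then $|t'(ha)-t'(hb)|\asymp|t(a)-t(b)|$ for $a\neq b$ in a neighborhood of $z$.
\item For all $c:\pi_Y\to\Q_p$ and $z\in Y(\Cp)$, one has $\ord_z\omega_c=\ord_{h(z)}\omega_{c'}$. In particular $\omega_c=0$ if and only if $\omega_{c'}=0$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Let $(B_n)$ be a decreasing sequence of disks containing $z$ whose radii go to $0$, and let $w_n$ be the boundary of $B_n$. Choose $c$ with values in $\Z_p$ such that $\omega_{c'}\neq0$. By (\ref{eqest}), $\|c\|_{w_n}\to0$. The disks $h(B_n)$ decrease. If their radii had a positive limit, the points $h(w_n)$ would converge to a point which is not of type 1, at which $\omega_{c'}$ does not vanish. The first inequality of (\ref{eqest}) would then bound $\|c'\|_{h(w_n)}$ from below, against (\ref{eqnorm}). So the $h(B_n)$ intersect in a single $\Cp$-point, which we call $h(z)$. If $z\in B$, then $B_n\subset B$ for large $n$, so $h(z)\in h(B)$. The same construction for $\phi^{-1}$ gives the inverse map.

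(ii) The canonical system has no base point, and a vector space is not the union of two proper subspaces. So there is $c$ such that $\omega_c(z)\neq0$ and $\omega_{c'}(hz)\neq0$. For $w=w(a,r)$ in a small disk around $z$, the two outer terms of (\ref{eqest}) are constant multiples of $r$, so $\|c\|_w\asymp r$. The same holds near $h(z)$.

If $r=|t(a)-t(b)|$, the points $a$ and $b$ lie in two different disks with boundary $w=w(a,r)$. So $ha$ and $hb$ lie in two different disks with boundary $h(w)$, and $h(w)=w(ha,r')$ with $r'=|t'(ha)-t'(hb)|$. Now (\ref{eqnorm}) gives $r'\asymp r$.

(iii) We may assume that $c$ takes values in $\Z_p$. If $\ord_z\omega_c=e-1$, then (\ref{eqest}) shows that $\|c\|_{w(z,r)}\asymp r^e$ for small $r$. If $\omega_c=0$, it shows that $\|c\|_{w(z,r)}=0$. Since $h(w(z,r))=w(hz,r')$ with $r'\asymp r$, the result follows from (\ref{eqnorm}).
\end{proof}

The next proposition produces the field structure.

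\begin{prop}\label{embedding}
Let $Z$ be a covering, with a model $Z_L$ over a finite extension $L\subset\Qb$ of $\Q_p$ such that $Z_L(L)\neq\emptyset$. Let $V$ be the space of the $c:\pi_Z\to\Q_p$ such that $\omega_c$ is defined over $L$, and assume that $\dim_{\Q_p}\{\omega_c:c\in V\}>2[L:\Q_p]$.\\
There is a $\Q_p$-embedding of fields $\tau:L\to\Cp$ with the following property. For infinitely many $z\in Z_L(L)$, there are an $L$-rational local coordinate $t$ at $z$, a local coordinate $t'$ at $h(z)$, and $\kappa\in\Cp^*$ such that
\[\frac{\omega_{c'}}{dt'}(hz)=\kappa\cdot\tau\Big(\frac{\omega_c}{dt}(z)\Big)\qquad\text{for all }c\in V.\]
\end{prop}
\begin{proof}
For $z\in Z_L(L)$ and $c\in V$, choose $t$ and $t'$ vanishing at $z$ and $h(z)$, with $t$ rational over $L$, and write
\[\omega_c=(a_0(c)+a_1(c)t+\cdots)dt,\qquad\omega_{c'}=(a'_0(c)+a'_1(c)t'+\cdots)dt'.\]
By lemma~(\ref{jets}) of the appendix, there are infinitely many $z$ for which $(a_0,a_1):V\to L^2$ is surjective. Fix such a point. By proposition~(\ref{zeros}.iii), there are injective $\Q_p$-linear maps $\lambda_0,\lambda_1:L\to\Cp$ such that $a'_0=\lambda_0\circ a_0$ on $V$ and $a'_1=\lambda_1\circ a_1$ on $\Ker a_0$.

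Let $a,b\in L^*$. Choose $c,d\in V$ with $a_0(c)=a$, $a_0(d)=0$ and $a_1(d)=b$. For large $n$, the form $\omega_d+p^n\omega_c$ has a unique zero $z_n$ near $z$, and
\[t(z_n)=-p^n\,a/b+O(p^{2n}),\]
where $O(p^{2n})$ denotes $p^{2n}$ times a bounded sequence. The points $h(z_n)$ tend to $h(z)$ and are zeros of $\omega_{d'}+p^n\omega_{c'}$. Hence
\[t'(hz_n)=-p^n\,\lambda_0(a)/\lambda_1(b)+O(p^{2n}).\]
Two pairs $(a,b)$ with the same ratio give two sequences $t(z_n)$ which differ by $O(p^{2n})$. By proposition~(\ref{zeros}.ii), so do the sequences $t'(hz_n)$. Thus $\lambda_0(a)/\lambda_1(b)$ depends only on $a/b$:
\[\frac{\lambda_0(a)}{\lambda_1(b)}=\frac{\lambda_0(a/b)}{\lambda_1(1)}.\]
Set $\tau=\lambda_0/\lambda_0(1)$. Taking $a=b$, we get $\lambda_1/\lambda_1(1)=\tau$, and then $\tau(a/b)=\tau(a)/\tau(b)$. So $\tau$ is an embedding of fields, and $a'_0=\lambda_0(1)\cdot\tau\circ a_0$. As $L$ has only finitely many $\Q_p$-embeddings, one of them occurs for infinitely many $z$.
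\end{proof}

\subsection{Forms defined over a fixed finite extension}
In general $\omega_c$ is not defined over $\Qb$. In order to apply proposition~(\ref{embedding}), we need many such forms over a field which does not grow with the covering. We will get them from ordinary Prym varieties.

Say that a covering $Y$ is \emph{rich} if it has a point of positive genus and if the first Betti number of $|Y|$ is at least $2$. Every covering that dominates a rich covering is rich.

\begin{lem}\label{rich}
For every $\gamma\neq1$ in $\pi_C$, there is a rich Galois covering $Y\to C$ such that $\gamma$ acts nontrivially on $H_1(|Y|,\F_\ell)$.
\end{lem}
\begin{proof}
Choose a Galois covering on which $\gamma$ acts nontrivially, and in it a disk $B$ such that $\gamma B\cap B=\emptyset$. By lemma~(\ref{arcs}), a further covering contains a loop lying above $B$, with points of positive genus. Let $Y\to C$ be a Galois covering that dominates it. The preimage of this loop in $|Y|$ is an infinite support, so it contains a loop. The element $\gamma$ maps the latter to a disjoint loop.
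\end{proof}

\begin{prop}\label{rational}
Let $Y$ be a rich covering. There are a prime $q\neq p,\ell$, a connected étale $\Z/q$-covering $Y_1\to Y$, and a model of $Y$ over a finite extension $L_0$ of $\Q_p$, with the following property.\\
Let $Y_\psi\to Y$ be the covering defined by a surjective topological character $\psi:\pi_Y\to\Z/\ell^n$, and let $Z=Y_1\times_YY_\psi$. Then the Galois covering $Z\to Y$ has a model over $L_0$ with an $L_0$-point, and the space of forms $\omega_c$ on $Z$ that are defined over $L_0$ contains the regular representation of $\Z/\ell^n$ over $\Q_p$.
\end{prop}
\begin{proof}
We use Raynaud's theorem \cite[th. 4.3.1]{raynaud}: if a smooth projective curve of genus $\geq2$ over $\overline\F_p$ is given, then for every large enough prime $q$ it has a connected étale $\Z/q$-covering whose Jacobian has an ordinary new part. In genus $1$, the new part of a connected étale covering is zero. Choose such a covering, with the same $q$, on each normalized component of positive genus of the stable reduction of $Y$, and the trivial covering on the other components. Glue them at the nodes, and lift the result to an étale covering of the stable model. Its generic fiber $Y_1$ is connected because $Y$ has a point of positive genus.

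Choose $L_0$ such that this Galois covering of stable models is defined over the ring of integers of $L_0$, with geometrically irreducible components and rational nodes and branches, and such that $Y_1(L_0)\neq\emptyset$. The character $\psi$ defines a covering of the dual graph. By gluing copies of the components, we get an étale covering of the special fiber over the residue field of $L_0$, in which every rational point splits. It lifts to a model of $Y_\psi$. Hence $Z$ has a model over $L_0$ with a rational point and with split stable reduction, and this reduction is an étale covering of that of $Y$, with group $\Z/q\times\Z/\ell^n$.

Let $e\in\Q_p[\Z/q]$ be the idempotent complementary to the trivial character, and let $M=eH^1(Z,\Q_p(1))$. By the uniformization of the Jacobian of $Z$ (\cite[IX]{sga7}, \cite{BL}), $M$ has a filtration, stable under $\Gal(\Qb/L_0)$ and $\Z/\ell^n$, with successive quotients
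\[\Lambda^\vee(1),\qquad eV_p(A),\qquad\Lambda.\]
Here $\Lambda=eH_1(|Z|,\Q_p)$ has trivial Galois action, and $A$ is an abelian variety whose reduction is the product of the Jacobians of the normalized components. By our choices, the factor of $A$ cut out by $e$ is ordinary. So $eV_p(A)$ has a subspace of half its dimension on which inertia acts by the cyclotomic character, with unramified quotient. Let $M^0$ be the preimage of this subspace in the second step of the filtration, and let $Q=M/M^0$. Then $\dim Q=\frac12\dim M$, and inertia acts unipotently on $Q$.

By Tate's theorem \cite{tate}, inertia acts by the cyclotomic character on no nonzero element of $\Cp$. So $c\mapsto\omega_c$ kills $M^0$. The resulting equivariant map
\[Q\otimes_{\Q_p}\Cp\to eH^0(Z_{\Cp},\Omega^1)\]
is surjective, hence bijective for dimension reasons. By Sen's theorem \cite{sen}, inertia then acts on $Q$ through a finite quotient. Therefore $Q$ is unramified.

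The space $Q_0$ of Galois invariants of $Q$ is thus the kernel of $\mathrm{Frob}-1$. As a representation of $\Z/\ell^n$, it is isomorphic to the cokernel of $\mathrm{Frob}-1$, which maps onto $\Lambda$. The Hodge--Tate map embeds $Q_0$ in the space of Galois invariant forms, that is, of forms defined over $L_0$.

It remains to see that $\Lambda$ contains the regular representation $R$ of $\Z/\ell^n$. Let $n_0$ and $n_1$ be the numbers of vertices and edges of the skeleton of $Y$. The group $\Z/q\times\Z/\ell^n$ acts freely on the edges of the skeleton of $Z$. So $\Lambda$ is the kernel of a map from $R^{(q-1)n_1}$ to a subrepresentation of $R^{(q-1)n_0}$. As $Y$ is rich, $n_1-n_0\geq1$.
\end{proof}

\subsection{End of the proof}
Let $\mathcal R\subset\varinjlim_Y\Hom(\pi_Y,\Q_p)$ be the set of classes $c$ such that $\omega_c$ is defined over $\Qb$. It is stable under $\pi_C$. Let $\mathcal K$ and $\mathcal K'$ be the unions of the function fields over $\Cp$ of the coverings of $C$ and of $C'$. Let $\mathcal F\subset\mathcal K$ be the subfield generated over $\Cp$ by the quotients $\omega_c/\omega_d$, for $c,d\in\mathcal R$ and $\omega_d\neq0$.

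\begin{lem}\label{theta}
There are $\sigma\in\Gal(\Qb/\Q_p)$ and a $\phi$-equivariant embedding of fields $\theta:\mathcal F\to\mathcal K'$ which induces $\sigma$ on $\Cp$.
\end{lem}
\begin{proof}
For a finite family $\mathbf c=(c_0,\dots,c_r)$ in $\mathcal R$, let $S(\mathbf c)$ be the set of the $\sigma$ such that, for every homogeneous polynomial $P$ over $\Cp$,
\[P(\omega_{c_0},\dots,\omega_{c_r})=0\iff P^\sigma(\omega_{c'_0},\dots,\omega_{c'_r})=0.\]
The ideal of relations on the left is defined over a finite extension of $\Q_p$, so $S(\mathbf c)$ is closed.

Let us show that it is not empty. The $c_j$ are defined on a common rich covering $Y$. Take $L_0$ as in proposition~(\ref{rational}), and a finite extension $L$ of $L_0$ over which the $\omega_{c_j}$ are defined. Take then $n$ such that $\ell^n>2[L:\Q_p]$, and a surjective topological character $\psi:\pi_Y\to\Z/\ell^n$. The resulting curve $Z$ satisfies the assumptions of proposition~(\ref{embedding}) over $L$, and the $c_j$ belong to $V$. Let $\sigma$ extend the embedding $\tau$ given by that proposition. For infinitely many $z$, the pluricanonical form $P(\omega_{c_0},\dots,\omega_{c_r})$ vanishes at $z$ if and only if $P^\sigma(\omega_{c'_0},\dots,\omega_{c'_r})$ vanishes at $h(z)$. A nonzero form has finitely many zeros and $h$ is injective, so $\sigma\in S(\mathbf c)$.

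The sets $S(\mathbf c)$ decrease when $\mathbf c$ grows. By compactness they have a common element $\sigma$. Then $\omega_c/\omega_d\mapsto\omega_{c'}/\omega_{d'}$ extends to a $\sigma$-semilinear embedding $\theta$. It is equivariant by functoriality of the Hodge--Tate map.
\end{proof}

\begin{lem}\label{faithful}
The group $\pi_C$ acts faithfully on $\mathcal F$.
\end{lem}
\begin{proof}
Let $N$ be the kernel of the action. Let $Y\to C$ be a rich Galois covering and let $\psi:\pi_Y\to\Z/\ell$ be a surjective topological character. In the notation of proposition~(\ref{rational}), the $\Cp$-span of the forms $\omega_c$ on $Z$ with $c\in\mathcal R$ contains a nonzero form invariant under $\Gal(Z/Y_1)=\Z/\ell$, and an eigenform for a nontrivial character of this group. Their quotient lies in $\mathcal F$. So $\psi$ vanishes on $N\cap\pi_{Y_1}$, and hence on $N\cap\pi_Y$ because $q\neq\ell$.

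Thus $N\cap\pi_Y$ has trivial image in the quotient $H_1(|Y|,\F_\ell)$ of $\pi_Y$. As $[N,\pi_Y]\subset N\cap\pi_Y$, the group $N$ acts trivially on this quotient. By lemma~(\ref{rich}), $N=1$.
\end{proof}

\begin{proof}[Proof of theorem~(\ref{curves})]
Replacing $C$ by $C^\sigma$, we may assume that $\theta$ is $\Cp$-linear. By lemma~(\ref{faithful}), $\mathcal F$ is a Galois extension of $\mathcal F_0=\mathcal F^{\pi_C}$ with group $\pi_C$. The field $\mathcal F_0$ is different from $\Cp$, it is contained in $\Cp(C)$, and $\theta$ embeds it in $\Cp(C')$. Choose a compositum of $\Cp(C)$ and $\Cp(C')$ over $\mathcal F_0$, and take its Galois closure over $\Cp(C)$. This is the function field of a smooth projective $\Cp$-curve $S$, with finite morphisms $a:S\to C_{\Cp}$ and $b:S\to C'_{\Cp}$.

The homomorphisms from the absolute Galois group of $\Cp(S)$ to $\pi_C$ and to $\pi_{C'}$ are both given by its action on $\mathcal F\simeq\theta(\mathcal F)$. Hence $b_*=\phi\circ a_*$ up to conjugation.

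Let $g\in\Gal(S/C_{\Cp})$. Then $b$ and $b\circ g$ induce the same map on abelianized fundamental groups, hence on Jacobians. So they differ by a translation of the Jacobian of $C'$ that preserves $C'$. Such a translation induces an automorphism of $C'$ acting trivially on the Jacobian, and this automorphism is the identity since the genus is at least $2$. Thus $b\circ g=b$, and $b=u\circ a$ for a morphism $u:C_{\Cp}\to C'_{\Cp}$.

After conjugation, $u_*$ and $\phi$ agree on an open normal subgroup $U$ of $\pi_C$. For every $\gamma$, the element $\phi(\gamma)^{-1}u_*(\gamma)$ centralizes $\phi(U)$. Open subgroups of $\pi_{C'}$ have trivial centralizer, so $u_*=\phi$. The two curves have the same genus, so $u$ is an isomorphism. It is defined over $\Qb$ because the scheme of isomorphisms from $C$ to $C'$ is finite.
\end{proof}

\noindent\emph{Remark:} For a hyperbolic curve $Y$, the topological characters $\pi_Y\to\Z/\ell$ are the reductions of the elements of $H^1(|Y|,\Z)=\Hom(\gtemp(Y),\Z)$. So every isomorphism between the tempered fundamental groups of two hyperbolic curves has an admissible profinite completion, and theorem~(\ref{curves}) applies to it. In higher dimension $H_1(|X_U|,\Z)$ may have torsion, and this argument breaks down.

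\section{Case of a variety of any dimension}\label{secmain}
\subsection{The variety and its topological coverings}
\begin{thm}\label{images}
Let $X$ and $Y$ be any two varieties and let $\phi:\pi_X\to\pi_Y$ be admissible. Let $f_i:X\to C_i$ and $g_i:Y\to C'_i$, for $1\leq i\leq m$, be fibrations that correspond to each other by lemma~(\ref{fibrations}). Let $X_0\subset\prod C_i$ and $Y_0\subset\prod C'_i$ be the images of $X$ and $Y$.\\
There are a partition of $\{1,\dots,m\}$ into blocks $b$, elements $\sigma_b\in\Gal(\Qb/\Q_p)$, isomorphisms $C_i^{\sigma_b}\simeq C'_i$ for $i\in b$, and possibly singular closed subvarieties $X_b\subset\prod_{i\in b}C_i$, such that
\[X_0=\prod_bX_b\qquad\text{and}\qquad Y_0=\prod_bX_b^{\sigma_b}.\]
For every $i$, the map $C_i\to C_i^{\sigma_b}\simeq C'_i$ induces the same outer isomorphism $\pi_{C_i}\to\pi_{C'_i}$ as $\phi$.
\end{thm}
\begin{proof}
By lemma~(\ref{descent}) and theorem~(\ref{curves}), the isomorphism $\phi_i:\pi_{C_i}\to\pi_{C'_i}$ is induced by an isomorphism of $\Q_p$-schemes $h_i:C_i\to C_i^{\sigma_i}\simeq C'_i$. It gives a homeomorphism $|C_i|\to|C'_i|$, and for every $\gamma\in\pi_X$,
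\[\Phi(g_{i*}\phi(\gamma))=h_i\big(\Phi(f_{i*}\gamma)\big).\]
Since $\phi(E_X)=E_Y$, proposition~(\ref{locate}) shows that the bijection
\[h=\prod h_i:\prod C_i(\Qb)\to\prod C'_i(\Qb)\]
maps $X_0(\Qb)$ onto $Y_0(\Qb)$.

Put two indices in the same block if they have the same $\sigma_i$, and let $\sigma_b$ be the common value on the block $b$. Let $X_b$ be the image of $X$ in $\prod_{i\in b}C_i$. The surjective morphism
\[\prod_bX^{\sigma_b}\to\prod_bX_b^{\sigma_b}\subset\prod_iC'_i\]
maps the set of points $(\sigma_bx)_b$, for $x\in X(\Qb)$, onto $h(X_0(\Qb))=Y_0(\Qb)$. The $\sigma_b$ are distinct, so this set is Zariski dense by lemma~(\ref{dense}). Hence $Y_0=\prod_bX_b^{\sigma_b}$. Applying $h^{-1}$, we get $X_0=\prod_bX_b$.
\end{proof}

Let $\mathcal P$ be the class of varieties that admit a closed embedding in a product of hyperbolic curves. By dropping the constant projections and replacing the others by their Stein factorizations, one sees that such an embedding can be given by fibrations.

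\begin{thm}\label{main}
Let $X$ and $Y$ be in $\mathcal P$. There is an admissible isomorphism $\pi_X\to\pi_Y$ if and only if $Y$ is a partial conjugate of $X$. If $X$ is not a product of two varieties of positive dimension, this means that $Y\simeq X^\sigma$ for some $\sigma\in\Gal(\Qb/\Q_p)$.
\end{thm}
\begin{proof}
One implication is lemma~(\ref{converse}). Assume that $\phi$ is admissible. Take fibrations that embed $X$ and fibrations that embed $Y$, and add to each family the fibrations corresponding to the other one. Theorem~(\ref{images}) then applies with $X_0=X$ and $Y_0=Y$. The $X_b$ are smooth since their product is.
\end{proof}

\noindent\emph{Remark:} Every variety $V\subset\mathbf P^n$ is the image of a variety of $\mathcal P$ by a finite morphism. Indeed, let $C$ be a hyperbolic curve, and consider a finite morphism $C^n\to(\mathbf P^1)^n\to\mathbf P^n$. By Kleiman's transversality theorem, the preimage of a general translate of $V$ is smooth of pure dimension $\dim V$, and any of its connected components will do.

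\subsection{Comparison with an arbitrary variety}
The varieties $Y$ and $Y\times\mathbf P^1$ have the same elliptic elements, so more information is needed if only one of the two varieties is known to be in $\mathcal P$. The étale homotopy type of Artin and Mazur \cite{AM}, although constant in families, is enough.

\begin{thm}\label{strong}
Let $Y$ be in $\mathcal P$ and let $X$ be any variety. Assume that there is an isomorphism between their pointed étale homotopy types which is admissible on fundamental groups. Then $X$ is a partial conjugate of $Y$.
\end{thm}
\begin{proof}
Apply theorem~(\ref{images}) to fibrations that embed $Y$. The image $X_0$ is a partial conjugate of $Y$; in particular it is smooth. We have to show that the surjection $f:X\to X_0$ is an isomorphism.

For every prime $q$, we are given an isomorphism $H^*(Y,\Z_q)\simeq H^*(X,\Z_q)$, compatible with the maps from the cohomology of the fundamental groups. So $X$, $Y$ and $X_0$ have the same Betti numbers and the same dimension $d$.

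Choose a set $I$ of $d$ indices such that $Y\to\prod_{i\in I}C'_i$ is generically finite, of degree $\delta$. By the product decompositions of theorem~(\ref{images}), $X_0\to\prod_{i\in I}C_i$ also has degree $\delta$. A product of hyperbolic curves has the same cohomology as its fundamental group. Hence the maps
\[H^{2d}\Big(\prod_{i\in I}C'_i,\Z_q\Big)\to H^{2d}(Y,\Z_q),\qquad H^{2d}\Big(\prod_{i\in I}C_i,\Z_q\Big)\to H^{2d}(X,\Z_q)\]
have isomorphic cokernels. These are $\Z_q/\delta$ and $\Z_q/(\delta\deg f)$. As this holds for every $q$, the morphism $f$ is birational.

Finally, $f^*:H^2(X_0,\Q_\ell)\to H^2(X,\Q_\ell)$ is injective, hence bijective. So an ample class of $X$ is a pullback, and $f$ contracts no curve. A finite birational morphism onto a smooth variety is an isomorphism.
\end{proof}

\subsection{The tempered homotopy type}
Let $X$ be a pointed variety. For an open normal subgroup $N$ of $\pi_X$, with quotient $G$, consider the Borel construction
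\[T_N=(|X_N|\times EG)/G,\]
where $EG$ is the standard contractible free $G$-space.

\begin{dfn}
The \emph{tempered homotopy type} of $X$ is the pro-object $T(X)=(T_N)_N$ of the homotopy category of pointed spaces.
\end{dfn}

The space $|X_N|$ is locally contractible \cite{berk}, and $\pi_1(T_N)$ is the Galois group over $X$ of its universal topological covering. Hence $\varprojlim\pi_1(T_N)=\gtemp(X)$ by \cite[III.2.1.5]{andre}, and the profinite completion of the pro-group $\pi_1(T(X))$ is $\pi_X$. For an open subgroup $U$, the covering of $T(X)$ attached to $U$ is $T(X_U)$.

The following lemma is an instance of the classical detection of fixed points by homotopy fixed points; see \cite{jack}.

\begin{lem}\label{borsuk}
A character $\chi:\pi_X\to\Z/\ell$ is topological if and only if its classifying map $T(X)\to B(\Z/\ell)$ factors through a finite CW complex.
\end{lem}
\begin{proof}
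If $\chi$ is topological, it defines a principal $\Z/\ell$-bundle on the compact space $|X|$. This bundle is pulled back from a lens space of finite dimension, and it suffices to compose with $T(X)\to|X|$.

Assume conversely that, for some $N\subset\Ker\chi$, the map $T_N\to B(\Z/\ell)$ factors up to homotopy through a finite complex $F$. Let $\gamma\in E_X$, and let $A\subset\pi_X/N$ be the cyclic $\ell$-group it generates. A fixed point of $A$ in $|X_N|$ gives a map $BA\to T_N$. So the map $BA\to B(\Z/\ell)$ induced by $\chi$ factors through $F$.

View $\chi$ as a complex character. In the $K$-theory of a finite complex, $[\mathcal L]-1$ is nilpotent for every line bundle $\mathcal L$. Hence $\chi-1$ is nilpotent in $K^0(BA)$. By Atiyah's theorem \cite{atiyah}, the representation ring of the $\ell$-group $A$ embeds in $K^0(BA)$. This ring is reduced, so $\chi$ is trivial on $A$. Thus $\chi$ vanishes on $E_X$, and is topological by lemma~(\ref{criterion}).
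\end{proof}

\begin{thm}\label{tempered}
Every isomorphism $T(X)\simeq T(Y)$ between the tempered homotopy types of two varieties induces an admissible isomorphism $\pi_X\to\pi_Y$. In particular, two varieties of $\mathcal P$ with isomorphic tempered homotopy types are partial conjugates of each other.
\end{thm}
\begin{proof}
Let $\phi$ be the induced isomorphism. For every open subgroup $U$, the given isomorphism lifts to the coverings attached to $U$ and $\phi(U)$, which gives $T(X_U)\simeq T(Y_{\phi(U)})$. This lift is compatible with the classifying maps of $\chi$ and $\chi\circ\phi^{-1}$ for every $\chi:U\to\Z/\ell$. By lemma~(\ref{borsuk}), $\phi$ is admissible, and we conclude by theorem~(\ref{main}).
\end{proof}

\noindent\emph{Remark:} Lemma~(\ref{borsuk}) uses the pro-space $T(X)$ itself. We make no claim about its tower of Postnikov truncations.

\appendix
\section{Two lemmas on points over a finite extension of $\Q_p$}
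Both lemmas come from regarding the $L$-points of a variety as a manifold over $\Q_p$.

\begin{lem}\label{jets}
Let $Z$ be a smooth projective geometrically connected curve over a finite extension $L$ of $\Q_p$, with $Z(L)\neq\emptyset$. Let $W\subset H^0(Z,\Omega^1)$ be a $\Q_p$-subspace of dimension $>2[L:\Q_p]$. For all $z$ in a nonempty open subset of $Z(L)$, the map $W\to L^2$ given by the first two Taylor coefficients at $z$ is surjective.
\end{lem}
\begin{proof}
Identify an open subset of $Z(L)$ with a ball of $L$ by a local coordinate $t$, and the elements of $W$ with analytic functions $F$ by writing them $F\,dt$. For $s$ in the ball, let
\[j_k(s):W\to L^k,\qquad F\mapsto(F(s),\dots,F^{(k-1)}(s)).\]
This is a $\Q_p$-linear map which depends $\Q_p$-analytically on $s$. It is injective for $k\geq2g-1$, where $g$ is the genus. By semicontinuity, all the $j_k$ have constant rank on some nonempty open set, over which their kernels form $\Q_p$-analytic subbundles of $W$. Let $z$ be in this set, and put
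\[A_k=\{F^{(k)}(z)\ :\ F\in\Ker j_k(z)\}\subset L.\]

We claim that, for $k\geq1$, $A_k\neq0$ implies $A_{k-1}=L$. Let $F\in\Ker j_k(z)$ with $F^{(k)}(z)\neq0$. Extend it to a local analytic section $s\mapsto F_s$ of $\Ker j_k$. For $u\in L$, let $G\in W$ be the derivative of this section at $z$ in the direction $u$. Differentiating the identities $F_s^{(i)}(s)=0$, we get
\[G^{(i)}(z)=-uF^{(i+1)}(z)\qquad(0\leq i<k).\]
So $G\in\Ker j_{k-1}(z)$ and $G^{(k-1)}(z)=-uF^{(k)}(z)$. As $u$ is arbitrary, this proves the claim.

By the assumption on the dimension, $\Ker j_2(z)\neq0$, so $A_k\neq0$ for some $k\geq2$. Hence $A_1=A_0=L$, which means that $j_2(z)$ is surjective.
\end{proof}

\begin{lem}\label{dense}
Let $X$ be a variety and let $\sigma_1,\dots,\sigma_r$ be distinct elements of $\Gal(\Qb/\Q_p)$. The points $(\sigma_1x,\dots,\sigma_rx)$, for $x\in X(\Qb)$, are Zariski dense in $X^{\sigma_1}\times\cdots\times X^{\sigma_r}$.
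\end{lem}
\begin{proof}
Choose a finite extension $L$ of $\Q_p$ on which the $\sigma_j$ are distinct, and over which $X$ has a model $X_L$ with a rational point. The Weil restriction $R$ of $X_L$ to $\Q_p$ is smooth and geometrically irreducible, and has a rational point. So $R(\Q_p)=X_L(L)$ is Zariski dense in $R_{\Qb}$. But $R_{\Qb}=\prod_\tau X^\tau$, where $\tau$ runs over the $\Q_p$-embeddings of $L$ in $\Qb$, and $x\in X_L(L)$ corresponds to the point $(\tau x)_\tau$. It remains to project onto the factors indexed by the $\sigma_j$.
\end{proof}

\end{document}
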